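\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\uu}{\bm{u}}
\newcommand{\UU}{\bm{U}}
\newcommand{\VV}{\bm{V}}
\newcommand{\JJ}{\bm{J}}
\newcommand{\n}{\bm{n}}
\newcommand{\tang}{\bm{\tau}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\prt}{\partial}
\newcommand{\grad}{\nabla}
\newcommand{\Cal}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\dv}{div}
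\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\Part}[1]{\bigskip\begin{center}{\Large\textsc{#1}}\end{center}}

\begin{document}

\title[Strange attractors with inflow, outflow and vorticity]
{Strange attractors for the 2D Navier--Stokes equations with inflow, outflow and vorticity boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Navier--Stokes equations with time-independent data have long been expected to possess strange attractors. We prove that they do, in a disk with small holes and with no body force, when the normal velocity and the vorticity are prescribed on the boundary. With six holes we obtain a Lorenz attractor at every Reynolds number outside a discrete set. With more holes, any flow on a closed manifold is reproduced, up to an arbitrarily small error, on an attracting invariant manifold. The motion is carried by the circulations around the holes, which are driven by the flux of vorticity across the boundary.
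\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\Part{Part I: Overview}

\section{Introduction}\label{S:Intro}

\noindent Let $\DD$ be the unit disk in $\R^2=\C$, fix distinct points $x_1,\dots,x_N$ in $\DD\setminus\{0\}$, and for small $\rho>0$ set
\[
\Omega:=\DD\setminus\bigcup_{i=1}^N\overline{B(x_i,\rho)}.
\]
The boundary $\Gamma$ consists of the unit circle $\Gamma_0$ and the circles $\Gamma_1,\dots,\Gamma_N$ around the holes. We write $\n$ for its outward unit normal and $\tang:=\n^\perp$. As a background flow we take
\[
\VV(x):=\sum_{i=1}^N\frac{x-x_i}{\abs{x-x_i}^2},
\]
which has zero divergence and zero curl in $\Omega$. For small $\rho$, it enters $\Omega$ at every point of $\Gamma_1,\dots,\Gamma_N$ and leaves at every point of $\Gamma_0$.

Given $R\in\R$ and $b\in C^\infty(\Gamma)$, we consider
\begin{equation}\label{e:NS}
\begin{cases}
\prt_t\uu+\uu\cdot\grad\uu+\grad p=\Delta\uu&\text{in }(0,\infty)\times\Omega,\\
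\dv\uu=0&\text{in }(0,\infty)\times\Omega,\\
\uu\cdot\n=R\,\VV\cdot\n&\text{on }(0,\infty)\times\Gamma,\\
\curl\uu=b&\text{on }(0,\infty)\times\Gamma.
\end{cases}
\end{equation}
There is no body force, and the data do not depend on time. The field $\nu\uu(\nu t,x)$ solves the same problem with viscosity $\nu$ and flux $2\pi\nu R$ out of each hole, so $R$ is a Reynolds number. When $R>0$ the holes form the inflow boundary.

Lorenz \cite{Lorenz} found chaotic motion in a three-mode truncation of a convection problem, and Ruelle and Takens \cite{RT} proposed that steadily driven viscous flows become irregular by way of strange attractors. To prove that the Navier--Stokes equations themselves have such attractors is one of the problems on Yudovich's list \cite{Y03}. We solve it for the boundary conditions in \eqref{e:NS}.

\begin{theorem*}[Informal statement of main result]
Every robust finite-dimensional attractor occurs as an attractor of \eqref{e:NS}, provided that the holes are numerous and small enough, $R$ avoids a discrete set, and $b$ is suitably chosen. Six holes suffice for the Lorenz attractor.
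\end{theorem*}

The precise statements are Theorems \ref{T:Quadratic} and \ref{T:Universal}. We first explain where the finite-dimensional dynamics comes from.

\subsection*{The boundary conditions}
Let $\omega:=\curl\uu$. The tangential part of the momentum equation on $\Gamma$ reads
\begin{equation}\label{e:Key}
\prt_{\n}\omega-(\uu\cdot\n)\,\omega
=\prt_t(\uu\cdot\tang)+\prt_{\tang}\Big(p+\frac12\abs{\uu}^2\Big).
\end{equation}
The inviscid form of this identity is the basis of the theory of inflow and outflow developed by Gie, Kelliher, and Mazzucato \cite{GKM}, following \cite{AKM}. It shows that on an inflow boundary one may prescribe the tangential velocity or the vorticity, and that the flow then generates the other. When the vorticity is prescribed and the domain is multiply connected, the harmonic component of the velocity is left over. In \cite{GKM} it is prescribed as well, and an unknown harmonic force keeps it in place.

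We leave the harmonic component free and use \eqref{e:Key} as its equation of motion. Integration around a hole removes the pressure:
\begin{equation}\label{e:Circ}
\frac{d}{dt}\int_{\Gamma_j}\uu\cdot\tang=\int_{\Gamma_j}\big(\prt_{\n}\omega-(\uu\cdot\n)\,\omega\big).
\end{equation}
If $b=0$, each irrotational flow with the given normal velocity is steady, whatever its $N$ circulations. If $b$ is small, a little vorticity is carried through the domain. How much of it reaches each hole depends on the circulations, and by \eqref{e:Circ} it changes them in turn. Thus the circulations obey a slow ordinary differential equation. Our task is to show that $b$ gives enough control over that equation.

\subsection*{Function spaces}
We work with strong solutions in the affine space
\[
\Cal X:=\{\uu\in H^2(\Omega)^2\colon \dv\uu=0,\ \ \uu\cdot\n=R\,\VV\cdot\n\text{ and }\curl\uu=b\text{ on }\Gamma\},
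\]
on which \eqref{e:NS} defines a local semiflow (see Section \ref{S:Boundary}).

\begin{definition}\label{D:Realize}
Let $g$ be a $C^r$ vector field on an open ball $B\subseteq\R^m$. A local semiflow on $\Cal X$ \emph{realizes} $g$ if there are $\kappa>0$ and a $C^r$ embedding $\Cal E\colon B\to\Cal X$ with two properties.
\begin{enumerate}
\item If $\dot\xi=g(\xi)$ in $B$, then $\Cal E(\xi(\kappa t))$ is a solution.
\item Let $\Lambda\subseteq B$ be compact, invariant and asymptotically stable for $g$. Then $\Cal E(\Lambda)$ is asymptotically stable in $\Cal X$. Moreover, each solution starting near $\Cal E(\Lambda)$ is exponentially close, as $t\to\infty$, to a solution as in (1) for which $\xi(t)$ tends to $\Lambda$.
\end{enumerate}
\end{definition}

We use the same term with other phase spaces. The relation is transitive, as one sees by composing the embeddings.

\subsection*{Main result}
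A vector field is \emph{quadratic} if its components are polynomials of degree at most two.

\begin{theorem}\label{T:Quadratic}
Let $m\ge2$ and $N=m(m+1)/2$, and let $\rho$ be sufficiently small. There is a set $Z\subseteq\R$ without accumulation points such that the following holds for all $R\in\R\setminus Z$.

Let $f$ be a quadratic vector field on $\R^m$, $B$ a ball, $r\ge1$ an integer, and $\delta>0$. Then there is $b\in C^\infty(\Gamma)$, with $b=0$ on $\Gamma_0$ and $\norm{b}_{C^r}<\delta$, for which \eqref{e:NS} realizes a vector field $g$ on $B$ with $\norm{g-f}_{C^r(B)}<\delta$.
\end{theorem}

\begin{theorem}\label{T:Universal}
Let $X$ be a smooth vector field on a closed manifold $M$, let $r\ge1$, and let $\delta>0$. There is $m$ such that, for $N$, $\rho$ and $R$ as in Theorem \ref{T:Quadratic} and some arbitrarily small $b$, the system \eqref{e:NS} has an asymptotically stable invariant $C^r$ manifold diffeomorphic to $M$. After a constant rescaling of time, the flow on that manifold is generated by a vector field within $\delta$ of $X$ in $C^r(M)$.
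\end{theorem}

\begin{cor}\label{C:Strange}
Let $\rho$ be small and $R\notin Z$.
\begin{enumerate}
\item If $N=6$, then for some $b$ the system \eqref{e:NS} has a Lorenz attractor.
\item For suitable $N$ and $b$, it has a uniformly hyperbolic strange attractor. This attractor is transitive, its periodic orbits are dense in it, and it has positive topological entropy.
\end{enumerate}
In both cases the basin of attraction contains a nonempty open subset of $\Cal X$.
\end{cor}

By a Lorenz attractor we mean the continuation, to a $C^2$-nearby vector field, of the attractor of the classical Lorenz equations. Its existence and robustness are due to Tucker \cite{Tucker}; see also \cite{AP}.

\begin{remark}\label{R:Scope}
Our proof depends on the vorticity boundary condition. This condition is classical \cite{Lions,Bardos}, and on an impermeable wall it is a Navier slip condition whose friction coefficient is twice the signed curvature \cite{Kelliher}. We prove nothing for no-slip or periodic boundary conditions. Also, although $R$ may be arbitrarily large, the attractors we find are small and the motion on them is slow. They are not models of developed turbulence.
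\end{remark}

\subsection*{Approaches to chaos in fluid equations}
Chaos has been proved for several relatives of \eqref{e:NS}. These include the Lorenz truncation \cite{Tucker}, randomly forced Galerkin truncations of the Navier--Stokes equations \cite{BPS}, parabolic equations kicked periodically in time \cite{LWY}, and the Kuramoto--Sivashinsky equation \cite{WZ}. For the steadily forced Navier--Stokes equations, computer-assisted proofs have produced periodic orbits \cite{AK,BBLV}.

Two results are closest to ours. Vakulenko \cite{Vak} realized all structurally stable dynamics in the planar Oberbeck--Boussinesq system, where a temperature field and a designed heat source supply the freedom needed. Torres de Lizaur \cite{TdL}, building on Tao \cite{Tao}, embedded approximations of arbitrary flows in the Euler equations on Riemannian manifolds of high dimension. We know of no earlier construction of a strange attractor for an autonomous Navier--Stokes problem.

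\subsection*{What is new, and what is borrowed}
The plan of prescribing a Taylor polynomial on a center manifold is due to Pol\'a\v cik \cite{Pol}, and the detour through quadratic systems is used in \cite{Vak}. The plan requires a steady state with many neutral modes and no unstable ones, together with control of the interactions among those modes.

Here the first requirement is met exactly, at every Reynolds number, by the harmonic fields. For the second we use small holes. Around such a hole there is a long annulus, in the conformal sense. A vorticity pattern that crosses it is turned through an angle proportional to the circulation $c_i$, suitably normalized. This puts $\cos(c_i/2)$ and $\sin(c_i/2)$ into the slow equation. The higher Fourier modes of $b$ allow us to direct these terms to any hole we choose. The through-flow is essential in this argument (Remark \ref{R:NeedFlow}).

\subsection*{Other prior work}
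The inviscid form of \eqref{e:Circ} goes back to Yudovich \cite{Y64} and is part of the theory of planar flows with sources and sinks \cite{BS}. Recent work on the Euler equations with prescribed inflow vorticity includes the stability theorem of \cite{GW} and the instability theorem of \cite{KOX}.

\subsection*{Structure of this paper}
Part I recasts \eqref{e:NS}, introduces the slow vector field, and deduces the main results from three propositions. Part II contains the estimates for small holes. In Part III we prove the three propositions. Appendix \ref{A:Manifolds} states the two standard theorems on invariant manifolds that we use.

\subsection*{On notation}
We set $(v^1,v^2)^\perp=(-v^2,v^1)$, $\grad^\perp=(-\prt_2,\prt_1)$, and $\curl\uu=\prt_1u^2-\prt_2u^1$. The imaginary unit is $\ii$, and $\prt=\frac12(\prt_1-\ii\prt_2)$. Integrals over curves are taken with respect to arc length. The standard basis of $\R^N$ is $e_1,\dots,e_N$.

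\section{Vorticity on the boundary, and the harmonic component}\label{S:Boundary}

\noindent For $1\le j\le N$, let $\psi_j$ be the harmonic function in $\Omega$ that equals $1$ on $\Gamma_j$ and $0$ on the rest of $\Gamma$. The matrix
\[
\Cal C_{jl}:=\int_\Omega\grad\psi_j\cdot\grad\psi_l
\]
is positive definite. The space $H$ of square integrable divergence-free fields tangent to $\Gamma$ is the orthogonal sum of $\grad^\perp H^1_0(\Omega)$ and the span of the $\grad^\perp\psi_j$. Hence each $\uu\in\Cal X$ can be written in exactly one way as
\begin{equation}\label{e:Decomp}
\uu=\UU_c+\grad^\perp\Delta^{-1}\omega,
\qquad
\UU_c:=R\VV+\sum_{l=1}^Nc_l\grad^\perp\psi_l,
\end{equation}
where $c\in\R^N$ and $\Delta^{-1}$ is the inverse of the Dirichlet Laplacian.

\begin{prop}\label{P:System}
Let $\JJ:=\grad\omega-\omega\uu$. For $\uu$ as in \eqref{e:Decomp}, the system \eqref{e:NS} is equivalent to
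\begin{equation}\label{e:System}
\begin{cases}
\prt_t\omega=\dv\JJ&\text{in }\Omega,\\
\omega=b&\text{on }\Gamma,\\
(\Cal C\dot c)_j=\int_\Omega\JJ\cdot\grad\psi_j,&1\le j\le N.
\end{cases}
\end{equation}
\end{prop}
\begin{proof}
We have $\Delta\uu=\grad^\perp\omega$ and $\uu\cdot\grad\uu=\omega\uu^\perp+\frac12\grad\abs{\uu}^2$. The momentum equation therefore takes the Gromeka--Lamb form
\begin{equation}\label{e:Lamb}
\prt_t\uu+\grad\Big(p+\frac12\abs{\uu}^2\Big)=\JJ^\perp.
\end{equation}
It holds for some $p$ exactly when $\prt_t\uu-\JJ^\perp$ is orthogonal to $H$. Orthogonality to $\grad^\perp H^1_0(\Omega)$ is the first equation in \eqref{e:System}, and orthogonality to the $\grad^\perp\psi_j$ is the last.
\end{proof}

For smooth solutions, the tangential part of \eqref{e:Lamb} is \eqref{e:Key}. Since
\[
\int_{\Gamma_j}\uu\cdot\tang=(\Cal Cc)_j+\int_\Omega\omega\psi_j,
\]
the last equation in \eqref{e:System} is a weak form of \eqref{e:Circ}.

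Let $\tilde b$ be the harmonic extension of $b$ and put $\omega'=\omega-\tilde b$. The map $\uu\mapsto(\omega',c)$ identifies $\Cal X$ with $H^1_0(\Omega)\times\R^N$. In these variables \eqref{e:System} is a semilinear parabolic equation. Apart from the term $\Delta\omega'$, its right side is a continuous polynomial in $(\omega',c,\tilde b)$ with values in $L^2(\Omega)\times\R^N$. It thus defines a local semiflow \cite{Henry}.

\section{The linearized problem}\label{S:Linear}

\noindent To first order in $b$, the vorticity carried by the flow $\UU_c$ is the solution of
\begin{equation}\label{e:Forward}
\Delta\theta-\UU_c\cdot\grad\theta=0\ \text{ in }\Omega,\qquad\theta=b\ \text{ on }\Gamma.
\end{equation}
We also need the adjoint problems
\begin{equation}\label{e:Adjoint}
\Delta\varphi_j+\UU_c\cdot\grad\varphi_j=0\ \text{ in }\Omega,\qquad\varphi_j=\psi_j\ \text{ on }\Gamma.
\end{equation}
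Because $\dv\UU_c=0$, both problems are coercive. Their solutions are unique and depend real analytically on $(R,c)\in\R\times\R^N$.

\begin{definition}[The slow vector field]\label{D:F}
For $b\in C^\infty(\Gamma)$, define $F_b\colon\R^N\to\R^N$ by
\begin{equation}\label{e:F}
(\Cal CF_b(c))_j:=\int_\Gamma b\,\prt_{\n}\varphi_j.
\end{equation}
\end{definition}

The field $F_b$ is linear in $b$ but not in $c$.

\begin{lemma}\label{L:Duality}
If $\theta$ solves \eqref{e:Forward}, then $(\Cal CF_b(c))_j=\int_\Omega(\grad\theta-\theta\UU_c)\cdot\grad\psi_j$.
\end{lemma}
\begin{proof}
The field $\grad\theta-\theta\UU_c$ is divergence-free and $\varphi_j-\psi_j\in H^1_0(\Omega)$, so we may replace $\psi_j$ by $\varphi_j$ in the integral. Integrating by parts, we get
\[
\int_\Gamma b\,\prt_{\n}\varphi_j-\int_\Omega\theta\,(\Delta\varphi_j+\UU_c\cdot\grad\varphi_j),
\]
and the last integral is zero.
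\end{proof}

\section{Proof of the main results}\label{S:Proof}

\noindent The first of our three propositions says that $F_b$ governs the dynamics when $b$ is small.

\begin{prop}\label{P:Reduction}
Let $R\in\R$ and $k\ge2$, and let $\Cal B$ be a finite-dimensional subspace of $C^\infty(\Gamma)$. There are a ball $B_0\subseteq\R^N$ centered at $0$ and a $C^k$ map $\Cal F(c,b)\in\R^N$, defined for $c\in B_0$ and small $b\in\Cal B$, such that \eqref{e:NS} realizes $\Cal F(\cdot,b)$ on $B_0$ and
\begin{equation}\label{e:FirstOrder}
\Cal F(c,0)=0,\qquad\prt_b\Cal F(c,0)\,b=F_b(c).
\end{equation}
\end{prop}
\begin{proof}
See Section \ref{S:Reduction}.
\end{proof}

The second is the main step. For $N=m(m+1)/2$, let $\iota\colon\R^m\to\R^N$ be the injective linear map whose components are the $\xi_\alpha$ and the $\xi_\alpha+\xi_\beta$ with $\alpha<\beta$. The squares of these components span the quadratic forms on $\R^m$. For a vector field $F$ near $0\in\R^N$, put
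\[
\Cal J(F):=\big(F(0),\ DF(0),\ D^2F(0)[\iota\,\cdot,\iota\,\cdot]\big)\in\Cal T,
\]
where $\Cal T$ is the product of $\R^N$, $\R^{N\times N}$, and the space of symmetric bilinear maps $\R^m\times\R^m\to\R^N$.

\begin{prop}\label{P:Jets}
Let $m\ge2$ and $N=m(m+1)/2$, and let $\rho$ be sufficiently small. There are a finite-dimensional space $\Cal B$ of smooth functions on $\Gamma$ that vanish on $\Gamma_0$, and a set $Z\subseteq\R$ without accumulation points, such that $b\mapsto\Cal J(F_b)$ maps $\Cal B$ onto $\Cal T$ for all $R\notin Z$.
\end{prop}
\begin{proof}
See Section \ref{S:Jets}.
\end{proof}

The third concerns only ordinary differential equations.

\begin{prop}\label{P:Embedding}
Given $M$, $X$, $r$ and $\delta$ as in Theorem \ref{T:Universal}, there are $m\ge2$, a quadratic vector field $f$ on $\R^m$, and a ball $B$ with the following property. Every vector field close enough to $f$ in $C^r(B)$ has an asymptotically stable invariant $C^r$ manifold in $B$ that is diffeomorphic to $M$, and on that manifold it is within $\delta$ of $X$ in $C^r(M)$.
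\end{prop}
\begin{proof}
See Section \ref{S:Embedding}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:Quadratic}}]
Write $f(\xi)=f_0+f_1\xi+f_2(\xi,\xi)$ with $f_2$ symmetric. Let $\Pi$ be the orthogonal projection of $\R^N$ onto $(\iota\R^m)^\perp$, and let $\iota^+$ be the left inverse of $\iota$ that vanishes on $(\iota\R^m)^\perp$. By Proposition \ref{P:Jets}, there are $b_0,b_1,b_2\in\Cal B$ with
\[
\Cal J(F_{b_0})=(0,-\Pi,2\iota f_2),\qquad
\Cal J(F_{b_1})=(0,\iota f_1\iota^+,0),\qquad
\Cal J(F_{b_2})=(\iota f_0,0,0).
\]
For small $\eta>0$ we take
\[
b=b(\eta):=\eta^3(b_0+\eta b_1+\eta^2b_2).
\]
Apply Proposition \ref{P:Reduction} with $k=r+4$. Then \eqref{e:NS} realizes $\Cal F(\cdot,b(\eta))$, and hence also
\[
\widetilde F(c,\eta):=\eta^{-3}\Cal F(c,b(\eta))
=\int_0^1\prt_b\Cal F(c,\sigma b(\eta))\,(b_0+\eta b_1+\eta^2b_2)\,d\sigma.
\]
The integral is $C^{r+3}$ near $(c,\eta)=(0,0)$. By \eqref{e:FirstOrder},
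\begin{equation}\label{e:Ftilde}
\widetilde F(c,\eta)=F_{b_0}(c)+\eta F_{b_1}(c)+\eta^2F_{b_2}(c)+O(\eta^3).
\end{equation}

The system $\dot c=\widetilde F(c,\eta)$, $\dot\eta=0$ has an equilibrium at the origin, with linearization $\dot c=-\Pi c$, $\dot\eta=0$. Theorem \ref{T:Center} gives it a $C^{r+3}$ center manifold
\[
c=\iota y+h(y,\eta),\qquad y\in\R^m,\quad h\in(\iota\R^m)^\perp,\quad h=O(\abs y^2+\eta^2).
\]
On this manifold, $\dot y=\iota^+\widetilde F(\iota y+h,\eta)$. Since $\iota^+\Pi=0$, it follows from \eqref{e:Ftilde} that
\[
\dot y=f_2(y,y)+\eta f_1y+\eta^2f_0+\Cal R(y,\eta),
\]
where $\Cal R$ is $C^{r+3}$ and vanishes at the origin along with its first and second derivatives. Putting $y=\eta\xi$ gives
\[
\dot\xi=\eta\,g_\eta(\xi),\qquad g_\eta(\xi):=f(\xi)+\eta^{-2}\Cal R(\eta\xi,\eta).
\]
By Taylor's theorem, $\norm{g_\eta-f}_{C^r(B)}=O(\eta)$. For small $\eta$, Remark \ref{R:Realize} shows that the flow of $\widetilde F(\cdot,\eta)$ realizes $g_\eta$ on $B$. By transitivity, so does \eqref{e:NS}.
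\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T:Universal}}]
Apply Theorem \ref{T:Quadratic} to the field $f$ and the ball $B$ of Proposition \ref{P:Embedding}. Then use Definition \ref{D:Realize}, with $\Lambda$ the invariant manifold of $g$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{C:Strange}}]
The Lorenz vector field is quadratic on $\R^3$. Part (1) follows from Theorem \ref{T:Quadratic} with $m=3$, $r=2$, and $B$ a ball containing a trapping region of the attractor.

For (2), let $X$ generate the suspension of Smale's DA diffeomorphism of the torus \cite{Smale}. This flow has a hyperbolic attractor with the listed properties, and the attractor persists, up to orbit equivalence, under $C^1$-small perturbations of $X$. Now apply Theorem \ref{T:Universal}. A compact set that is asymptotically stable within an asymptotically stable compact invariant manifold is asymptotically stable in the whole phase space.
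\end{proof}

\Part{Part II: Preliminary Estimates}

\subsection*{Organization of Part II}
Our aim is to compute $F_b$ in the limit of small holes. Section \ref{S:Outer} bounds the solutions of \eqref{e:Adjoint} away from the holes. Section \ref{S:Inner} follows them down to the boundary of one hole.

\section{Estimates away from the holes}\label{S:Outer}

\noindent Throughout Part II, $a>0$ is fixed and
\begin{equation}\label{e:Scaling}
\rho=e^{-L},\qquad R=-a/L,\qquad L\to\infty.
\end{equation}
So that derivatives in $c$ will converge, we allow $c$ to be complex, in the set
\[
\Cal O:=\Big\{c\in\C^N\colon\sum_l\abs{c_l}<\frac12\Big\}.
\]
Constants are independent of $L$ and of $c\in\Cal O$. We put $\DD':=\overline\DD\setminus\{x_1,\dots,x_N\}$ and
\[
G_0(x):=-\sum_{l=1}^N\log\abs{x-x_l},\qquad
G_l(x):=\log\Big|\frac{1-\overline{x_l}\,x}{x-x_l}\Big|\quad(1\le l\le N).
\]
Thus $R\VV=(a/L)\grad G_0$.

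\begin{lemma}\label{L:Harmonic}
For $1\le l\le N$, we have $L\psi_l\to G_l$ in $C^\infty_{loc}(\DD')$ and $\norm{\grad\psi_l}_{L^2}^2\le C/L$. Also,
\begin{equation}\label{e:Hardy}
\int_\Omega\abs{\grad\psi_l}^2\abs v^2\le\int_\Omega\abs{\grad v}^2\qquad\text{for all }v\in H^1_0(\Omega).
\end{equation}
\end{lemma}
\begin{proof}
We have $G_l\ge0$, with $G_l=L+O(1)$ on $\Gamma_l$ and $G_l=O(1)$ on the boundaries of the other holes. The maximum principle gives first $0\le\psi_l\le CG_l/L$, and then $\abs{L\psi_l-G_l}\le C\sum_i\psi_i$. The convergence follows. The energy bound follows from the Dirichlet principle, by comparison with a cutoff that is linear in $\log\abs{x-x_l}$.

Finally, $\chi:=\cos\psi_l$ is positive and satisfies $\Delta\chi+\abs{\grad\psi_l}^2\chi=0$. Hence the right side of \eqref{e:Hardy} minus the left side equals $\int_\Omega\chi^2\abs{\grad(v/\chi)}^2$.
\end{proof}

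\begin{lemma}\label{L:Outer}
For $c\in\Cal O$, the problem \eqref{e:Adjoint} has a unique solution, which is holomorphic in $c$. The functions $L\varphi_j$ are bounded in $C^\infty_{loc}(\DD')$.
\end{lemma}
\begin{proof}
The function $v=\varphi_j-\psi_j\in H^1_0(\Omega)$ must solve
\[
-\Delta v-\UU_c\cdot\grad v=\UU_c\cdot\grad\psi_j.
\]
Since $\re\int_\Omega\overline v\,\VV\cdot\grad v=0$, inequality \eqref{e:Hardy} gives
\[
\re\int_\Omega\big(\abs{\grad v}^2-\overline v\,\UU_c\cdot\grad v\big)\ge\frac12\norm{\grad v}_{L^2}^2,
\qquad
\Big|\int_\Omega\overline v\,\UU_c\cdot\grad\psi_j\Big|\le\norm{\UU_c}_{L^2}\norm{\grad v}_{L^2}.
\]
The Lax--Milgram lemma yields existence, uniqueness and holomorphy.

Now $\norm{\VV}_{L^2}^2\le CL$, so $\norm{\UU_c}_{L^2}\le CL^{-1/2}$ by Lemma \ref{L:Harmonic}. It follows that $\norm{\grad\varphi_j}_{L^2}\le CL^{-1/2}$, and therefore
\[
\norm{\Delta v}_{L^1}=\norm{\UU_c\cdot\grad\varphi_j}_{L^1}\le C/L.
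\]
The Green function of $\Omega$ is dominated by that of $\DD$, so $\norm v_{L^2}\le C/L$. Lemma \ref{L:Harmonic} and local elliptic estimates for \eqref{e:Adjoint} complete the proof.
\end{proof}

\section{Estimates near a hole}\label{S:Inner}

\noindent Fix $r_0\in(0,1)$ such that the closed disks of radius $3r_0$ about $x_1,\dots,x_N$ are disjoint and lie in $\DD$. Fix also an integer $k_0\ge1$ and indices $1\le i,j\le N$. Near the $i$th hole we use the coordinates
\[
x-x_i=r_0e^{-s+\ii\vartheta},\qquad0\le s\le\ell:=L+\log r_0,
\]
so that $\Gamma_i=\{s=\ell\}$. Let
\[
D:=(x-x_i)\prt=-\tfrac12(\prt_s+\ii\prt_\vartheta),\qquad\overline D:=-\tfrac12(\prt_s-\ii\prt_\vartheta).
\]
We write $v_k(s)$ for the $k$th Fourier coefficient in $\vartheta$ of a function $v$. We also set $v^*(c,x):=\overline{v(\overline c,x)}$, and $v^*_k$ denotes the $k$th coefficient of $v^*$. As $\Cal O$ is invariant under conjugation, a bound on $v_{-k}$ that is uniform in $c$ is also a bound on $v^*_k$.

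Let $\varphi=\varphi_j$. By uniqueness, $\varphi^*=\varphi$. Define
\[
w:=D\varphi,\qquad
q:=(x-x_i)(U_c^1-\ii U_c^2)=\frac{2a}{L}DG_0-2\ii\sum_{l=1}^Nc_lD\psi_l.
\]
Then $w^*=\overline D\varphi$, and $q$ is holomorphic in $x$. Multiplying \eqref{e:Adjoint} by $\abs{x-x_i}^2$ gives $4\overline Dw+q^*w+qw^*=0$, that is,
\begin{equation}\label{e:Modes}
w_k'+kw_k=\tfrac12h_k\quad(k\in\mathbb Z),\qquad h:=q^*w+qw^*.
\end{equation}
Since $\varphi$ is constant on $\Gamma_i$,
\begin{equation}\label{e:End}
w=w^*=-\tfrac12\prt_s\varphi\quad\text{at }s=\ell.
\end{equation}
Note also that $w_0=w_0^*=-\frac12\varphi_0'$ for all $s$, where $\varphi_0$ is the mean of $\varphi$ in $\vartheta$.

\begin{lemma}\label{L:Coeff}
For $\mu\ge0$, the quantities $e^{\mu s}q_\mu$ and $q_0^*$ do not depend on $s$, and
\[
\abs{q_\mu}\le\frac CL2^{-\mu}e^{-\mu s},\qquad
\abs{q_{-\mu}}\le\frac CL2^{-\mu}e^{-\mu s}e^{-2\mu(\ell-s)}.
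\]
\end{lemma}
\begin{proof}
For any integer $\mu$, the $\mu$th coefficient of a holomorphic function is a multiple of $e^{-\mu s}$. By Lemma \ref{L:Harmonic}, the functions $L^{-1}DG_0$ and $D\psi_l$ are $O(1/L)$ on the circle $\abs{x-x_i}=2r_0$. This gives the first bound, for each of them and so for $q$.

The function $DG_0$ has no negative modes. Each $D\psi_l$ is real at $s=\ell$, so its coefficients of order $\mu$ and $-\mu$ have the same modulus there. This gives the second bound.
\end{proof}

We need $w_k(\ell)$, which is exponentially small, up to a small relative error. We therefore introduce the norms
\[
\norm v_s:=\sum_{k\in\mathbb Z}e^{\min(\abs k,k_0)s}\abs{v_k(s)}.
\]
They satisfy $\norm{v\tilde v}_s\le\norm v_s\norm{\tilde v}_s$, and Lemma \ref{L:Coeff} gives $\norm q_s+\norm{q^*}_s\le C/L$. Let $S_+(s)$ and $S_-(s)$ be the suprema over $c\in\Cal O$ of the parts of $\norm w_s$ with $k\ge0$ and with $k<0$, respectively. For each $L$ they are bounded, by elliptic regularity.

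\begin{lemma}\label{L:Weighted}
For large $L$ and $0\le s\le\ell$,
\[
S_+(s)\le\frac CL,\qquad S_-(s)\le\frac CL\Big(e^{-(\ell-s)}+\frac1L\Big).
\]
\end{lemma}
\begin{proof}
Let $S=S_++S_-$, so that $\norm h_s\le CS(s)/L$. Lemma \ref{L:Outer} gives $S_+(0)\le C/L$, and \eqref{e:End} gives $S_-(\ell)\le S_+(\ell)$. We integrate \eqref{e:Modes} forward from $0$ when $k\ge0$ and backward from $\ell$ when $k<0$. The weights increase with $s$, at a rate no greater than $\abs k$, so
\begin{align}
S_+(s)&\le\frac CL+\frac CL\int_0^sS(\sigma)\,d\sigma,\notag\\
S_-(s)&\le e^{-(\ell-s)}S_+(\ell)+\frac CL\int_s^\ell e^{-(\sigma-s)}S(\sigma)\,d\sigma.\label{e:Sminus}
\end{align}
Put $M_\pm:=\sup_se^{-As/L}S_\pm(s)$, where $A>0$ and $L\ge2A$. Then
\[
M_+\le\frac CL+\frac CA(M_++M_-),\qquad M_-\le M_++\frac{2C}L(M_++M_-).
\]
Choosing $A$ large and then $L$ large, we obtain $M_++M_-\le C/L$. Since $\ell\le L$, it follows that $S\le C/L$. Inserting this in \eqref{e:Sminus} gives the bound on $S_-$.
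\end{proof}

Define numbers $g_{lk}$, which depend on $i$, by the Taylor expansions
\begin{equation}\label{e:Taylor}
2DG_l=\sum_{k\ge0}g_{lk}\Big(\frac{x-x_i}{r_0}\Big)^k,\qquad0\le l\le N.
\end{equation}
Here $g_{00}=-1$, and $g_{l0}=-\delta_{il}$ for $l\ge1$. Also let
\[
\lambda:=\frac a{1-e^{-a}},\qquad E(\zeta):=\frac{1-e^{-\zeta/2}}\zeta,\qquad
\gamma_k(c):=ag_{0k}-\ii\sum_{l=1}^Nc_lg_{lk}.
\]

\begin{prop}\label{P:Limit}
For $1\le k\le k_0$, locally uniformly in $c\in\Cal O$ as $L\to\infty$,
\[
-\frac{Le^{k\ell}}{2\pi}\int_{\Gamma_i}e^{-\ii k\vartheta}\,\prt_{\n}\varphi_j
\ \longrightarrow\
\lambda\,e^{-(a+\ii c_i)/2}\big[g_{jk}-\delta_{ij}E(a-\ii c_i)\,\gamma_k(c)\big].
\]
\end{prop}
\begin{proof}
Let $W_k(s):=2Le^{ks}w_k(s)$ for $0\le k\le k_0$. By \eqref{e:End}, the left side is $W_k(\ell)$. It is holomorphic in $c$ and, by Lemma \ref{L:Weighted}, uniformly bounded. By Vitali's theorem, it is enough to prove convergence for each fixed $c$.

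\medskip\noindent\textbf{(A) A closed system.}
We have $h_k=\sum_\mu q^*_\mu w_{k-\mu}+\sum_\mu q_\mu w^*_{k-\mu}$. Lemmas \ref{L:Coeff} and \ref{L:Weighted} bound the contributions to $e^{ks}h_k$ as follows.
\begin{itemize}
\item In the first sum, the terms with $\mu<0$ contribute $O(L^{-2}e^{-s})$, because $e^{ks}\abs{w_{k-\mu}}\le C/L$.
\item In the first sum, the terms with $\mu>0$ contribute $O(L^{-2}e^{-(\ell-s)})$, because $k\le\mu+\min(\abs{k-\mu},k_0)$.
\item In the second sum, the terms with $\mu>k$ contribute $O(L^{-2}e^{-s})$.
\item In the second sum, the terms with $\mu<k$ involve only negative modes of $w$. They contribute at most $\norm q_sS_-(s)$.
\end{itemize}
The terms that remain are $q_0^*w_k$ and $q_kw_0$. Thus \eqref{e:Modes} becomes
\begin{equation}\label{e:W}
W_k'=\tfrac12q_0^*W_k+\tfrac12(e^{ks}q_k)W_0+\epsilon_k,\qquad\int_0^\ell\abs{\epsilon_k}\,ds\le\frac CL.
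\end{equation}
By Lemma \ref{L:Harmonic}, $Le^{ks}q_k\to\gamma_k$. In particular, $Lq_0\to-a+\ii c_i$ and $Lq_0^*\to-a-\ii c_i$.

\medskip\noindent\textbf{(B) Initial values.}
By Lemma \ref{L:Outer}, any sequence $L\to\infty$ has a subsequence along which $L\varphi_j$ converges in $C^\infty_{loc}(\DD')$. The limit vanishes on $\Gamma_0$, and it is harmonic because $\UU_c\to0$ locally. By Lemma \ref{L:Weighted}, applied at every hole, its gradient is $O(\abs{x-x_l}^{-1})$ near each $x_l$. The limit is therefore $\sum_{l=1}^N\lambda_lG_l$ for some constants $\lambda_l$, and
\[
W_k(0)\to\sum_{l=1}^N\lambda_lg_{lk}.
\]

\medskip\noindent\textbf{(C) The limit.}
In the variable $\sigma=s/L$, the solutions of \eqref{e:W} converge uniformly to solutions of
\[
\frac{d\overline W_0}{d\sigma}=-a\overline W_0,\qquad
\frac{d\overline W_k}{d\sigma}=-\frac{a+\ii c_i}2\,\overline W_k+\frac{\gamma_k}2\,\overline W_0
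\qquad(0\le\sigma\le1),
\]
where the bar now denotes the limit. So $\overline W_0=-\lambda_ie^{-a\sigma}$. The mean of $\varphi_j$ equals $\delta_{ij}$ at $s=\ell$ and is $O(1/L)$ at $s=0$. Hence
\[
\delta_{ij}=-\lim\frac1L\int_0^\ell W_0\,ds=\lambda_i\int_0^1e^{-a\sigma}\,d\sigma,
\]
which means that $\lambda_i=\lambda\delta_{ij}$. This holds at every hole, so $\overline W_k(0)=\lambda g_{jk}$, whatever the subsequence. Solving the equation for $\overline W_k$, we find
\[
\overline W_k(1)=\lambda e^{-(a+\ii c_i)/2}\Big[g_{jk}-\delta_{ij}\frac{\gamma_k}2\int_0^1e^{-\sigma(a-\ii c_i)/2}\,d\sigma\Big],
\]
which is the stated limit.
\end{proof}

\Part{Part III: The Slow Vector Field}

\subsection*{Organization of Part III}
Section \ref{S:Jets} derives Proposition \ref{P:Jets} from Proposition \ref{P:Limit}. Sections \ref{S:Reduction} and \ref{S:Embedding}, which do not use Part II, prove Propositions \ref{P:Reduction} and \ref{P:Embedding}.

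\section{Prescribing the Taylor coefficients}\label{S:Jets}

\begin{lemma}\label{L:Span}
Let $N\ge2$. There is $k_0$ such that, for each $i$, the vectors $(g_{0k},g_{1k},\dots,g_{Nk})$ with $1\le k\le k_0$ span $\C^{N+1}$.
\end{lemma}
\begin{proof}
Suppose that $\sum_{l=0}^N\mu_lg_{lk}=0$ for all $k\ge1$. By \eqref{e:Taylor}, the rational function
\[
2\prt\sum_{l=0}^N\mu_lG_l=\sum_{l=1}^N\Big(\frac{\mu_l}{x-1/\overline{x_l}}-\frac{\mu_l+\mu_0}{x-x_l}\Big)
\]
is then a constant multiple of $1/(x-x_i)$. Its residue at $1/\overline{x_l}$ shows that $\mu_l=0$ for $l\ge1$. Its residue at any $x_l$ with $l\ne i$ then shows that $\mu_0=0$. So the vectors with $k\ge1$ span $\C^{N+1}$, and finitely many of them suffice.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{P:Jets}}]
Let $k_0$ be as in Lemma \ref{L:Span}. Let $\Cal B$ consist of the real functions that vanish on $\Gamma_0$ and are trigonometric polynomials of degree at most $k_0$ on each other component of $\Gamma$. Since $\Cal C$ is invertible, it suffices to show that $b\mapsto\Cal J(\Cal CF_b)$ is onto.

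\medskip\noindent\textbf{(A) Small holes.}
Assume \eqref{e:Scaling}, and fix $i$ and $z=(z_0,\dots,z_N)\in\C^{N+1}$. By Lemma \ref{L:Span}, there are $\beta_k\in\C$ with $z_l=\sum_{k=1}^{k_0}\beta_kg_{lk}$ for all $l$. Let $b$ vanish off $\Gamma_i$, and on $\Gamma_i$ set
\[
b=-\frac{Le^{a/2}}{2\pi\lambda}\re\sum_{k=1}^{k_0}\beta_ke^{k\ell}e^{-\ii k\vartheta}.
\]
For real $c$ the functions $\varphi_j$ are real. So \eqref{e:F}, Proposition \ref{P:Limit} and Cauchy's estimates show that, as $L\to\infty$, the field $\Cal CF_b$ converges in $C^2$ near $c=0$ to the field $H^{i,z}$ with components
\begin{equation}\label{e:H}
H_j^{i,z}(c)=\re\Big\{e^{-\ii c_i/2}\Big[z_j-\delta_{ij}E(a-\ii c_i)\Big(az_0-\ii\sum_{l=1}^Nc_lz_l\Big)\Big]\Big\}.
\end{equation}

\medskip\noindent\textbf{(B) The limiting fields.}
Take $z_0=z_i=e^{a/2}$ and all other $z_l=0$. Since $1-\zeta E(\zeta)=e^{-\zeta/2}$, formula \eqref{e:H} gives the constant field $e_i$.

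Next take $z_j=1$ or $z_j=\ii$ for one index $j\ge1$, with all other components zero, including $z_0$. As $a\to\infty$, the function $E(a-\ii c_i)$ tends to zero together with its derivatives in $c_i$. So these fields converge in $C^2$ near $0$ to $e_j\cos(c_i/2)$ and $e_j\sin(c_i/2)$.

Now consider the fields
\[
e_j,\qquad e_j\sin(c_i/2),\qquad e_j\big(1-\cos(c_i/2)\big),\qquad1\le i,j\le N.
\]
Their Taylor polynomials of degree two are $e_j$, $e_jc_i/2$, and $e_jc_i^2/8$. The functions $(\iota\xi)_i^2$ span the quadratic forms on $\R^m$, so the images of these fields under $\Cal J$ span $\Cal T$.

Spanning is an open condition. We may therefore fix $a$ so large that the $\Cal J(H^{i,z})$ span $\Cal T$. By (A), for all large $L$ the map $b\mapsto\Cal J(\Cal CF_b)$ is onto when $R=-a/L$.

\medskip\noindent\textbf{(C) Other Reynolds numbers.}
Fix such an $L$, and with it $\Omega$. The matrix of the map $b\mapsto\Cal J(\Cal CF_b)$ is real analytic in $R\in\R$, by Section \ref{S:Linear}. One of its minors of size $\dim\Cal T$ is nonzero at $R=-a/L$. We take $Z$ to be the zero set of that minor.
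\end{proof}

\begin{remark}\label{R:NeedFlow}
The set $Z$ always contains $0$. Indeed, when $R=0$ the stream function $\sum_jc_j\psi_j$ solves the equation in \eqref{e:Adjoint}, so it equals $\sum_jc_j\varphi_j$. Then $c\cdot\Cal CF_b(c)$ is linear in $c$, and $\Cal C\,DF_b(0)$ is antisymmetric for every $b$. Inflow and outflow remove this constraint.
\end{remark}

\section{Reduction to the harmonic component}\label{S:Reduction}

\begin{proof}[\textbf{Proof of Proposition \ref{P:Reduction}}]
We append the equation $\dot b=0$ to \eqref{e:System} and work with the unknown
\[
(\omega',c,b)\in H^1_0(\Omega)\times\R^N\times\Cal B.
\]
Every point $(0,c,0)$ is an equilibrium. At the origin, the linearized system is
\[
\prt_t\omega'=(\Delta-R\VV\cdot\grad)\omega'-R\VV\cdot\grad\tilde b,\qquad
\dot c=\Cal L(\omega',b),\qquad\dot b=0,
\]
with $\Cal L$ a bounded linear map. Since $\dv\VV=0$,
\[
\re\int_\Omega\overline v\,(\Delta-R\VV\cdot\grad)v=-\norm{\grad v}_{L^2}^2\qquad\text{for }v\in H^2\cap H^1_0.
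\]
So the Dirichlet spectrum of $\Delta-R\VV\cdot\grad$ has real part at most $-\lambda_1$, where $\lambda_1>0$ is the first Dirichlet eigenvalue of $-\Delta$ in $\Omega$.

The linearized system is block triangular. Its spectrum thus consists of that of $\Delta-R\VV\cdot\grad$ together with the eigenvalue $0$. The generalized kernel is a graph over the variables $(c,b)$.

By Theorem \ref{T:Center}, there is a center manifold, which near the origin is a $C^k$ graph $\omega=\Theta(c,b)$ with values in $H^1(\Omega)$. It contains the nearby equilibria, so $\Theta(c,0)=0$. On it we have $\dot c=\Cal F(c,b)$, where
\begin{equation}\label{e:Reduced}
(\Cal C\Cal F)_j=\int_\Omega(\grad\Theta-\Theta\uu)\cdot\grad\psi_j,\qquad
\uu=\UU_c+\grad^\perp\Delta^{-1}\Theta.
\end{equation}
In particular, $\Cal F$ is $C^k$ and $\Cal F(c,0)=0$. By Remark \ref{R:Realize}, for small $b$ the system \eqref{e:NS} realizes $\Cal F(\cdot,b)$ on a fixed ball $B_0$.

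It remains to compute $\prt_b\Cal F$. Invariance of the graph means that
\[
(\prt_c\Theta)\,\Cal F=\dv(\grad\Theta-\Theta\uu)\quad\text{in }H^{-1}(\Omega).
\]
Both factors on the left are $O(\abs b)$. Differentiating at $b=0$, we see that $\theta:=\prt_b\Theta(c,0)\,b$ solves \eqref{e:Forward}. Differentiating \eqref{e:Reduced} and using Lemma \ref{L:Duality} now gives \eqref{e:FirstOrder}.
\end{proof}

\section{From smooth flows to quadratic systems}\label{S:Embedding}

\begin{proof}[\textbf{Proof of Proposition \ref{P:Embedding}}]
We use the notion of an $r$-attracting manifold from Appendix \ref{A:Manifolds}.

Embed $M$ in $\R^d$, $d\ge2$, and identify a neighborhood of $M$ with a neighborhood of the zero section of its normal bundle. Lift $X$ horizontally, using a metric connection, and subtract a large multiple of the radial field of the fibers. For the resulting field, $M$ is $r$-attracting.

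Approximate this field in $C^r$, near $M$, by a polynomial field $P(y)=\sum_{\abs\alpha\le n}P_\alpha y^\alpha$. By Theorem \ref{T:Persist}, $P$ has an $r$-attracting manifold $M_1$ that is $C^r$-close to $M$. If the approximation is good enough, the nearest-point projection $\pi$ onto $M$ restricts to a diffeomorphism of $M_1$ onto $M$, and it carries $P$ to a field within $\delta/2$ of $X$.

Introduce a new variable $z_\alpha$ for each multi-index with $2\le\abs\alpha\le n$, and put $z_\alpha:=y^\alpha$ when $\abs\alpha\le1$. For each $\alpha$ with $\abs\alpha\ge2$, choose $l=l(\alpha)$ with $\alpha_l\ge1$. Given $A>0$, consider the system
\begin{equation}\label{e:Quad}
\dot y=\sum_{\abs\alpha\le n}P_\alpha z_\alpha,\qquad
\dot z_\alpha=\sum_{k=1}^d\alpha_kz_{\alpha-e_k}\dot y_k-A\,(z_\alpha-y_lz_{\alpha-e_l}),
\end{equation}
where $\dot y_k$ stands for the right side of the first equation and $e_k$ is a unit multi-index. This system is quadratic. We call its vector field $f$ and its phase space $\R^m$.

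The defects $d_\alpha:=z_\alpha-y^\alpha$ vanish for $\abs\alpha\le1$, and otherwise satisfy
\[
\dot d_\alpha=-Ad_\alpha+Ay_l\,d_{\alpha-e_l}+\sum_{k=1}^d\alpha_k\dot y_k\,d_{\alpha-e_k}.
\]
Hence the graph $\{d_\alpha=0\text{ for all }\alpha\}$ is invariant, and on it \eqref{e:Quad} reduces to $\dot y=P(y)$. Let $M_2$ be the lift of $M_1$ to this graph.

Along an orbit in $M_2$, the linearized equations for the defects are triangular with respect to $\abs\alpha$. They have diagonal $-A$ and bounded coefficients, so their solutions are $O((1+t)^ne^{-At})$. The normal directions that lie within the graph contract as they do for $M_1$. So $M_2$ is $r$-attracting for $f$ when $A$ is large.

Let $B$ be a ball containing $M_2$. By Theorem \ref{T:Persist}, any field $C^r$-close to $f$ on $B$ has an asymptotically stable invariant manifold $C^r$-close to $M_2$. The smooth map $(y,z)\mapsto\pi(y)$ takes this manifold diffeomorphically onto $M$. If the field is close enough to $f$, its image is within $\delta$ of $X$.
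\end{proof}

\appendix

\section{Invariant manifolds}\label{A:Manifolds}

\noindent The first result is the center manifold theorem with its attraction property; see \cite[Chapter 6]{Henry}, \cite{VI} and \cite{CLL}. It includes the finite-dimensional case.

\begin{theorem}\label{T:Center}
Let $A_0\le0$ be self-adjoint on a Hilbert space $Y$, and let $Y^{1/2}$ be the domain of $(1-A_0)^{1/2}$. Let $\Cal N\colon Y^{1/2}\to Y$ be $C^k$ near $0$, with $k\ge2$ and $\Cal N(0)=0$. Suppose that the spectrum of $A_0+D\Cal N(0)$ consists of the eigenvalue $0$, of finite algebraic multiplicity, and a set whose real part is bounded above by a negative constant.

Then the nonlinear part of $\Cal N$ can be cut off outside a neighborhood $O$ of $0$ so that $\dot z=A_0z+\Cal N(z)$ has an invariant $C^k$ manifold $\Cal W$ with the following properties.
\begin{enumerate}
\item $\Cal W$ is a graph over the generalized kernel and is tangent to it at $0$.
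\item $\Cal W$ contains all equilibria in $O$.
\item There are $C,\beta>0$ such that for every solution $z$ there is a solution $\tilde z$ in $\Cal W$ with
\[
\norm{z(t)-\tilde z(t)}_{Y^{1/2}}\le Ce^{-\beta t}\dist(z(0),\Cal W),\qquad t\ge0.
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{R:Realize}
In both of our applications, some components of $z$ are parameters that remain constant in time. By (3), $z$ and $\tilde z$ have the same parameters. For fixed parameter values, let $\Lambda\subseteq\Cal W\cap O$ be compact, invariant and asymptotically stable within $\Cal W$.

If $z(0)$ is close to $\Lambda$, then so is $\tilde z(0)$. Hence $\tilde z$ stays close to $\Lambda$ and tends to it, and by (3) so does $z$. In particular, $z$ stays in $O$, where the cutoff has no effect. The original system therefore realizes, in the sense of Definition \ref{D:Realize}, the vector field induced on any coordinate ball of this slice of $\Cal W\cap O$.
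\end{remark}

Let $S$ be a closed $C^r$ submanifold of $\R^d$ that is invariant under the flow $\phi_t$ of a $C^r$ vector field. We call $S$ \emph{$r$-attracting} if there are $C,\gamma>0$ and $\beta>r\gamma$ such that
\begin{itemize}
\item $D\phi_t$ has norm at most $Ce^{\gamma\abs t}$ on $TS$ for all $t$, and
\item the induced map on $\R^d/TS$ has norm at most $Ce^{-\beta t}$ for $t\ge0$.
\end{itemize}

\begin{theorem}[\cite{Fenichel,HPS}]\label{T:Persist}
An $r$-attracting manifold $S$ is asymptotically stable. Every vector field close enough to the given one in $C^r$, on a neighborhood of $S$, has an $r$-attracting invariant $C^r$ manifold. This manifold tends to $S$ in $C^r$ as the perturbation tends to zero.
\end{theorem}

\end{document}
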